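\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\bH{{\mathbb H}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\O{{\mathcal O}}
\def\PV{{\mathcal{PV}}}
\def\d{{\rm d}}
\def\Crit{\mathop{\rm Crit}}
\def\Ker{\mathop{\rm Ker}}
\def\Om{\Omega}
\def\pd{\partial}
\def\w{\wedge}
\def\bu{\bullet}
\def\ra{\rightarrow}
\def\longra{\longrightarrow}
\def\ge{\geqslant}
\def\le{\leqslant}
\begin{document}

\title{Degeneration of the virtual de Rham spectral sequence\\ for sheaves of vanishing cycles}
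\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a nonconstant holomorphic function on a connected complex $n$-manifold $U$, with arbitrary critical locus $X$. The virtual de Rham complex of Behrend and Fantechi is the first page of a spectral sequence $E_r$ of sheaves on $X$. We determine how many pages are needed to reach the vanishing cycles of $f$.

\smallskip
\noindent(a) The spectral sequence always degenerates at $E_n$, and the stalks of $E_n$ have the dimensions of the stalks of the perverse sheaf $\PV^\bu_{U,f}$. More precisely, the torsion in the $j^{\rm th}$ cohomology sheaf of $(\Om_U^\bu[[\hbar]],\hbar\d-\d f)$ is killed by $\hbar^{j-1}$.

\smallskip
\noindent(b) These bounds are sharp for every $n\ge2$, and $E_{n-1}$ can have infinite-dimensional stalks. In particular the virtual de Rham complex need not be constructible when $n\ge3$.

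\smallskip
\noindent(c) Dimca's conjecture holds: if $f$ is a homogeneous polynomial in $n$ variables, an exact form $a\,\d x/f^q$ of degree zero has a primitive with a pole of order at most $q+n-2$.

\smallskip
\noindent(d) The compactly supported Betti numbers of any complex affine variety are determined by ranks of explicit matrices of singly exponential size.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Let $U$ be a connected complex manifold of dimension $n$, let $f:U\ra\C$ be a nonconstant holomorphic function, and set $X=\Crit(f)$. There are two natural complexes on $X$. One is topological, the perverse sheaf of vanishing cycles $\PV^\bu_{U,f}$. The other is made of coherent sheaves: the cohomology sheaves of the Koszul complex $(\Om_U^\bu,\d f\w)$ inherit the de Rham differential, giving the {\it virtual de Rham complex}
\begin{equation}
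\bigl(\cH^*(\Om^\bu_U,\d f\w),\,\d\bigr).
\label{eq1}
\end{equation}
Both are local models for objects on an intersection of complex Lagrangians $L\cap M$. Brav, Bussi, Dupont, Joyce and Szendr\H oi \cite{BBDJS} glue the first to a perverse sheaf $P^\bu_{L,M}$, and the second is studied by Behrend and Fantechi \cite{BeFa}.

Behrend and Fantechi stated that \eqref{eq1} is constructible \cite[Th.~5.2]{BeFa}, and proposed that a spectral sequence should lead from it to a perverse sheaf. As is pointed out in \cite[\S 6.2]{BBDJS}, their proof of constructibility rests on a result which turned out to be false. The spectral sequence comes from the {\it twisted de Rham complex}
\begin{equation*}
\cB^\bu_{U,f}=\bigl(\Om^\bu_U[[\hbar]],\ \hbar\d-\d f\w\bigr),
\end{equation*}
filtered by powers of $\hbar$. Its page $(E_1,d_1)$ is \eqref{eq1}. After inverting $\hbar$, the complex $\cB^\bu_{U,f}$ computes vanishing cycles, by Sabbah and Saito \cite{SaSa}, and Gunningham and Safronov \cite{GuSa} prove the global version for $P^\bu_{L,M}$. So the difference between \eqref{eq1} and $\PV^\bu_{U,f}$ lies in the $\hbar$-torsion of the cohomology of $\cB^\bu_{U,f}$.

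We give a sharp bound on this torsion, valid for all singularities. Our results are Theorems \ref{thm3}, \ref{thm4}, \ref{thm5a} and \ref{thm5b}:
\begin{itemize}
\item[(a)] The torsion of $\cH^j(\cB^\bu_{U,f})$ is killed by $\hbar^{j-1}$. Hence $d_r=0$ for $r\ge n$, and the stalks of $E_n^j$ have the same finite dimensions as those of $\cH^{j-n}(\PV^\bu_{U,f})$. At a singular point $x$ of $X$, the spectral sequence already degenerates at page $\dim T_xX$.

\item[(b)] For each $n\ge2$ there is a polynomial in $n$ variables with $d_{n-1}\ne0$, for which $E_1,\ldots,E_{n-1}$ all have infinite-dimensional stalks. So the constructibility statement of \cite{BeFa} is false for $n\ge 3$, and no fixed later page repairs it.

\item[(c)] Let $f$ be a homogeneous polynomial in $n$ variables. If $a\,\d x/f^q$ is exact and of degree zero, it has a primitive with pole order at most $q+n-2$. When $f$ defines a smooth projective hypersurface, Griffiths \cite{Grif} showed that $q-1$ suffices. For general $f$, Dimca \cite{Dimc} proved that $q+C-2$ suffices for a constant $C$ depending on $f$, and conjectured that one can take $C=n$. We follow the formulation of Lairez \cite{Lair}, whose algorithm for periods of rational integrals depends on this constant.

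\item[(d)] If $f$ is homogeneous of degree $\delta$, the Betti numbers of its Milnor fibre are given by linear algebra on polynomial forms of degree at most $2n\delta$. Consequently the compactly supported Betti numbers of an arbitrary affine variety are determined by ranks of matrices of singly exponential size. For smooth projective varieties a result of this kind is due to Scheiblechner \cite{Sche}.
\end{itemize}

The closest earlier work is that of Barlet and Saito \cite{BaSa} on Brieskorn modules of non-isolated singularities. They show that the torsion of these modules is killed by some power of $\pd_t^{-1}$, the counterpart of our $\hbar$, and that it need not be finitely generated. The failure of constructibility in (b) for $n=3$ is implicit in this second result. What we add is an exponent independent of $f$, and its sharpness in every dimension.

To prove (a), we factor multiplication by $\hbar^{j-1}$ through the hypercohomology of a complex $\cS^\bu$ on a resolution of $f^{-1}(0)$, and show that this hypercohomology is a free $\C[[\hbar]]$-module. The complex $\cS^\bu$ is the d\'ecalage of the twisted de Rham complex, in the sense of Deligne and Berthelot--Ogus \cite[\S 8]{BeOg}. Its local cohomology is found by a variant of Steenbrink's calculation \cite{Stee}. Pulling back to a modification and returning by a trace is modelled on the proof of the Brian\c con--Skoda theorem by Lipman and Teissier \cite{LiTe}.

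One point is left open. We compute the stalks of $E_n$, but we do not prove that $E_n$ is locally constant along a stratification. See Remark \ref{rem3}.

\medskip
\noindent{\bf Conventions.} Sheaves are taken in the complex analytic topology, and cohomology has coefficients in $\C$. For a sheaf $\cF$, we write $\cF[[\hbar]]$ for the sheaf $V\mapsto\cF(V)[[\hbar]]$. `Torsion' means killed by a power of $\hbar$.

\section{Background on twisted de Rham complexes}
\label{s2}

\subsection{The $\hbar$-adic spectral sequence}
\label{s21}

\begin{dfn}
Let $(C^\bu,D)$ be a complex of torsion-free $\C[[\hbar]]$-modules. For $r\ge1$, define subspaces of $C^j/\hbar C^j$ by
\begin{align*}
Z_r^j&=\bigl\{\omega\bmod\hbar:\ \omega\in C^j,\ D\omega\in\hbar^rC^{j+1}\bigr\},\\
B_r^j&=\bigl\{\omega\bmod\hbar:\ \omega\in C^j,\ \hbar^{r-1}\omega\in DC^{j-1}\bigr\}.
\end{align*}
Set $E_r^j=Z_r^j/B_r^j$, and define $d_r:E_r^j\ra E_r^{j+1}$ by $d_r[\omega]=[\hbar^{-r}D\omega]$. This is the usual Bockstein spectral sequence: $E_1=H^*(C^\bu/\hbar C^\bu)$, and $E_{r+1}$ is the cohomology of $(E_r,d_r)$. A morphism of such complexes which is a quasi-isomorphism modulo $\hbar$ induces isomorphisms on all pages. The same definitions apply to complexes of sheaves, and commute with taking stalks.
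\label{def21}
\end{dfn}

\begin{lem}
Write $H^j=H^j(C^\bu)$, and let $T^j\subseteq H^j$ be the torsion submodule.

\smallskip
\noindent{\bf(i)} If $\hbar^kT^j=0$, then $d_r:E_r^{j-1}\ra E_r^j$ is zero for $r>k$.

\smallskip
\noindent{\bf(ii)} If $\hbar^kT^j=\hbar^kT^{j+1}=0$, then $E_r^j\cong H^j/(T^j+\hbar H^j)$ for $r>k$.
\label{lem21}
\end{lem}

\begin{proof}
Suppose $D\omega=\hbar^ru$ with $r>k$. Then $u$ is a cycle with torsion class, so under the relevant hypothesis $\hbar^ku=D\eta$ for some $\eta$. Thus $u\bmod\hbar$ lies in $B_r$, proving (i). Also $\omega-\hbar^{r-k}\eta$ is a cycle congruent to $\omega$ modulo $\hbar$. So in (ii), $Z_r^j$ consists of the reductions of all cycles, and $B_r^j$ of the reductions of the cycles with torsion class.
\end{proof}

\subsection{Twisted de Rham complexes and vanishing cycles}
\label{s22}

\begin{dfn}
Let $U$ be a complex $n$-manifold, $f:U\ra\C$ holomorphic, and $X=\Crit(f)$. Write $\cB^\bu_{U,f}$ for $\Om^\bu_U[[\hbar]]$ with the differential $D=\hbar\d-\d f\w$, and $E_r^j(f)$ for the sheaves given by Definition \ref{def21}. They are supported on $X$, and $(E_1(f),d_1)$ is the complex \eqref{eq1}.

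For $x\in X$, write $MF_f(x)$ for the Milnor fibre of $f$ at $x$. Then $\cH^{j-n}(\PV^\bu_{U,f})_x\cong\tilde H^{j-1}(MF_f(x))$.
\end{dfn}

We use the comparison theorem of Sabbah and Saito \cite{SaSa} (see also \cite{GuSa}) only in the following form, and only to identify ranks.

\begin{thm}
For $x\in X$, the $\C((\hbar))$-vector space $\cH^j(\cB^\bu_{U,f})_x[\hbar^{-1}]$ has dimension $\dim_\C\tilde H^{j-1}(MF_f(x))$.
\label{thm2}
\end{thm}

Like $\PV^\bu_{U,f}$ in \cite[\S 5]{BBDJS}, the spectral sequence is unchanged by stabilization.

\begin{lem}
Define $f\boxplus z^2:U\times\C\ra\C$ by $(u,z)\mapsto f(u)+z^2$. There are isomorphisms $E_r^j(f)_x\cong E_r^{j+1}(f\boxplus z^2)_{(x,0)}$ commuting with the $d_r$.
\label{lem22}
\end{lem}

\begin{proof}
The map $\omega\mapsto\omega\w\d z$ commutes with $D$. The Koszul complex of $f\boxplus z^2$ is a shifted cone of multiplication by $2z$ on the pullback of the Koszul complex of $f$. So taking the coefficient of $\d z$ and setting $z=0$ is a quasi-isomorphism onto the latter. It is left inverse to our map modulo $\hbar$, which is therefore a quasi-isomorphism too.
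\end{proof}

\begin{rem}
Let $L,M$ be complex Lagrangians in a complex symplectic manifold $S$ of dimension $2n$. Locally we may take $S=T^*U$, with $L$ the zero section and $M$ the graph of $\d f$. The virtual de Rham complex of \cite{BeFa}, twisted by square roots of $K_L,K_M$ as in \cite[\S 6.2]{BBDJS}, is then locally \eqref{eq1}. The results of \S\ref{s3}--\S\ref{s4} concern stalks, so they apply to every such intersection.
\end{rem}

\section{Degeneration of the spectral sequence}
\label{s3}

This section proves the bound on which the rest of the paper depends.

\begin{thm}
Let $U$ be a complex $n$-manifold, $f:U\ra\C$ holomorphic, and $x\in\Crit(f)$, with $f$ not constant near $x$. Write $H^j=\cH^j(\cB^\bu_{U,f})_x$, and let $T^j\subseteq H^j$ be the torsion submodule. Then:
\begin{itemize}
\item[{\bf(a)}] $H^0=0$, and $\hbar^{j-1}T^j=0$ for $1\le j\le n$.
\item[{\bf(b)}] $H^j/T^j$ is a free $\C[[\hbar]]$-module of rank $\dim\tilde H^{j-1}(MF_f(x))$.
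\item[{\bf(c)}] The differential $d_r:E_r^{j-1}(f)_x\ra E_r^j(f)_x$ is zero for $r\ge j$. For all $r\ge n$ we have
\begin{equation}
E_r^j(f)_x\cong H^j/(T^j+\hbar H^j),\qquad
\dim E_r^j(f)_x=\dim\cH^{j-n}(\PV^\bu_{U,f})_x.
\label{eq31}
\end{equation}
\end{itemize}
\label{thm3}
\end{thm}

Stabilization gives a version which refers only to $X$.

\begin{cor}
Let $X=\Crit(f)$ and $x\in X$. For $r\ge\max(2,\dim T_xX)$, the differential $d_r$ vanishes at $x$, and $\dim E_r^j(f)_x=\dim\cH^{j-n}(\PV^\bu_{U,f})_x$.
\label{cor3}
\end{cor}

\begin{proof}
By the splitting lemma, near $x$ we can write $f=f'\boxplus z_1^2\boxplus\cdots\boxplus z_k^2$, where $f'$ is a function of $\dim T_xX$ variables. By Lemma \ref{lem22} and the Thom--Sebastiani theorem we may replace $f$ by $f'$. If $f'$ is not constant, apply Theorem \ref{thm3}(c). If it is constant, then $E_1$ is the de Rham complex of $X$, and the Poincar\'e lemma gives the result.
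\end{proof}

The proof of Theorem \ref{thm3} takes place on a resolution. Subtract a constant so that $f(x)=0$. By Hironaka's theorem (see \cite{BiMi} for the analytic case), after shrinking $U$ there is a proper modification $\pi:Y\ra U$, with $Y$ a complex manifold, such that $g=f\circ\pi$ is a monomial in suitable coordinates at each point of $g^{-1}(0)$. Write $Y_x=\pi^{-1}(x)$, a compact analytic subset of $g^{-1}(0)$.

\begin{dfn}
Define a complex of sheaves $(\cS^\bu,\nabla)$ on $Y$ by
\begin{equation*}
\cS^j=\bigl\{\omega\in\Om_Y^j[[\hbar]]:\ \d g\w\omega\in\hbar\,\Om_Y^{j+1}[[\hbar]]\bigr\},\qquad
\nabla=\hbar^{-1}D=\d-\hbar^{-1}\d g\w.
\end{equation*}
Here $\nabla$ maps $\cS^j$ to $\cS^{j+1}$ because $\d g\w\nabla\omega=-\d(\d g\w\omega)$. Define a $\C$-linear operator on $\cS^\bu$ by
\begin{equation*}
t=g+\hbar^2\pd_\hbar .
\end{equation*}
It preserves $\cS^\bu$. It commutes with $\nabla$, since $[g,\d]=-\d g\w$ and $[\hbar^2\pd_\hbar,-\hbar^{-1}\d g\w]=\d g\w$.

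A {\it $t$-module} is a $\C[[\hbar]]$-module with a $\C$-linear operator $t$ such that $t(cv)=c\,tv+\hbar^2(\pd_\hbar c)v$ for $c\in\C[[\hbar]]$. Morphisms are $\C[[\hbar]]$-linear maps commuting with $t$. For $\beta\in\C$, let $M_\beta$ be $\C[[\hbar]]$ with $t=\beta\hbar+\hbar^2\pd_\hbar$. Call a $t$-module {\it standard\/} if it is a finite direct sum of modules $M_\beta$ with $0<\beta\le1$.
\label{def3}
\end{dfn}

\begin{prop}
Let $y\in g^{-1}(0)$, with coordinates centred at $y$ in which $g=y_1^{a_1}\cdots y_k^{a_k}$, for $a_i\ge1$. Then each $\cH^q(\cS^\bu)_y$ is a standard $t$-module. Moreover there are cycles defined near $y$ which give a basis of $\cH^q(\cS^\bu)_{y'}$, consisting of generators of summands $M_\beta$, at every nearby point $y'$ of $\{y_1=\cdots=y_k=0\}$.
\label{prop31}
\end{prop}

\begin{prop}
The $t$-module $\bH^j(Y_x,\cS^\bu)$ has a finite filtration with standard quotients. In particular it is a free $\C[[\hbar]]$-module of finite rank.
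\label{prop32}
\end{prop}

These are proved in \S\ref{s31} and \S\ref{s32}, and Theorem \ref{thm3} is deduced in \S\ref{s33}.

\subsection{Proof of Proposition \ref{prop31}}
\label{s31}

We compute the cohomology of $\cS^\bu(\Delta)$ for a polydisc $\Delta$ centred at $y$. Set $a=(a_1,\ldots,a_k,0,\ldots,0)$, and write $a=eb$ with $e=\gcd(a_1,\ldots,a_k)$. Then $g=w^e$ for $w=y^b$.

A holomorphic form on $\Delta$ is a convergent series in the forms
\begin{equation*}
y^m\,\textstyle\bigwedge_{i\in I}\d\log y_i,\qquad m\in\Z_{\ge0}^n,\quad I\subseteq\{i:m_i>0\}.
\end{equation*}
Call $m$ the {\it weight\/} of such a term. Let $c\in\Z^n$ with $c\cdot a=0$, and put $\xi=\sum_ic_iy_i\pd_{y_i}$. As $\xi(g)=0$, contraction $\iota_\xi$ anticommutes with $\d g\w$. Hence it preserves $\cS^\bu(\Delta)$, and $\nabla\iota_\xi+\iota_\xi\nabla$ is the Lie derivative $L_\xi$, which multiplies terms of weight $m$ by $c\cdot m$.

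The operators $\d$, $\d g\w$ and $\iota_\xi$ all preserve the value of $c\cdot m$. So $\cS^\bu(\Delta)$ is the direct sum of the subcomplexes with $c\cdot m=0$ and with $c\cdot m\ne0$. On the second, $L_\xi$ is invertible, since dividing Taylor coefficients by nonzero integers preserves convergence on $\Delta$. Thus the second subcomplex is acyclic. Apply this in turn to a basis of the lattice $\{c:c\cdot a=0\}$. We conclude that $\cS^\bu(\Delta)$ has the same cohomology as its subcomplex with weights in $\Z_{\ge0}\,b$.

Let $R$ be the ring of holomorphic functions of $w$ on the disc $w(\Delta)$. Choose a splitting
\begin{equation*}
\langle\d\log y_1,\ldots,\d\log y_k\rangle_\C=\C\cdot\d\log w\oplus W.
\end{equation*}
Set $R_0=R$, and $R_i=wR$ for $i>0$. The elements of $\Om_Y^\bu[[\hbar]](\Delta)$ with weights in $\Z_{\ge0}\,b$ are the sums of terms $u\gamma$ and $v\,\d\log w\w\gamma$, where $\gamma$ runs through a basis of $\Lambda^iW$ for $0\le i<k$, and $u\in R_i[[\hbar]]$, $v\in wR[[\hbar]]$. Since $\d g=ew^e\,\d\log w$, such a sum lies in $\cS^\bu$ exactly when each $u$ is divisible by $\hbar$. We have
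\begin{equation*}
\nabla(\hbar u\gamma)=\bigl(\hbar w\pd_wu-ew^eu\bigr)\,\d\log w\w\gamma,\qquad
\nabla(v\,\d\log w\w\gamma)=0.
\end{equation*}
So our subcomplex is a direct sum, over $\gamma$, of the two-term complexes
\begin{equation}
\hbar w\pd_w-ew^e:\ R_i[[\hbar]]\longra wR[[\hbar]].
\label{eq32}
\end{equation}

Modulo $\hbar$, the map \eqref{eq32} is injective. Its cokernel has basis $w,\ldots,w^{e-1}$ if $i=0$, and $w,\ldots,w^e$ if $i>0$. Solving order by order in $\hbar$, we see that \eqref{eq32} is injective, with cokernel free over $\C[[\hbar]]$ on the same basis. The image of $w^l$ under \eqref{eq32} is $l\hbar w^l-ew^{l+e}$, so in cohomology
\begin{equation*}
t\bigl[w^l\,\d\log w\w\gamma\bigr]=\bigl[w^{l+e}\,\d\log w\w\gamma\bigr]=\tfrac le\,\hbar\,\bigl[w^l\,\d\log w\w\gamma\bigr].
\end{equation*}
As $0<l/e\le1$, the cohomology is standard. The basis $w^l\,\d\log w\w\gamma$ does not depend on $\Delta$ and involves only $y_1,\ldots,y_k$. It therefore works for the stalks at $y$ and at all nearby points of $\{y_1=\cdots=y_k=0\}$. \qed

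\subsection{Proof of Proposition \ref{prop32}}
\label{s32}

In $M_\gamma$ we have $(t-\beta\hbar)\hbar^i=(\gamma+i-\beta)\hbar^{i+1}$. Hence
\begin{equation}
\Ker\bigl(t-\beta\hbar:M_\gamma\ra M_\gamma\bigr)=
\begin{cases}\C\cdot\hbar^{\beta-\gamma},&\beta-\gamma\in\Z_{\ge0},\\ 0,&\text{otherwise.}\end{cases}
\label{eq33}
\end{equation}
Two distinct numbers in $(0,1]$ never differ by an integer. So a standard module is canonically $\bigoplus_{\beta\in(0,1]}V_\beta\otimes_\C M_\beta$, where $V_\beta=\Ker(t-\beta\hbar)$, and every morphism of standard modules is induced by linear maps between the $V_\beta$. It follows that {\it the cohomology of a complex of standard modules is standard}.

For $\beta\in(0,1]$, let $\cF^q_\beta$ be the kernel of $t-\beta\hbar$ on $\cH^q(\cS^\bu)\vert_{Y_x}$. By Proposition \ref{prop31}, these are constructible sheaves of $\C$-vector spaces, only finitely many are nonzero, and the natural map
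\begin{equation*}
\textstyle\bigoplus_\beta\cF_\beta^q\otimes_\C M_\beta\longra\cH^q(\cS^\bu)\vert_{Y_x}
\end{equation*}
is an isomorphism. As $Y_x$ is compact, its cohomology commutes with direct sums of sheaves, and $H^p(Y_x,\cF^q_\beta)$ is finite-dimensional. Thus
\begin{equation*}
H^p\bigl(Y_x,\cH^q(\cS^\bu)\bigr)\cong\textstyle\bigoplus_\beta H^p(Y_x,\cF_\beta^q)\otimes_\C M_\beta
\end{equation*}
is standard.

These groups form the second page of the hypercohomology spectral sequence converging to $\bH^{p+q}(Y_x,\cS^\bu)$. Both $t$ and the elements of $\C[[\hbar]]$ are endomorphisms of the complex $\cS^\bu$, so all its differentials are morphisms of $t$-modules. By induction every page is standard. The last page is the associated graded module of a finite filtration of $\bH^j(Y_x,\cS^\bu)$ by $t$-submodules. \qed

\subsection{Proof of Theorem \ref{thm3}}
\label{s33}

If $0\ne u\in\O_U[[\hbar]]_x$ and $Du=0$, the lowest nonzero coefficient $u_0$ of $u$ satisfies $u_0\,\d f=0$, which is impossible. So $H^0=0$. For $j\ge1$ we will construct $\C[[\hbar]]$-linear maps
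\begin{equation}
H^j\ {\buildrel A\over\longra}\ \bH^j(Y_x,\cS^\bu)\ {\buildrel B\over\longra}\ H^j
\qquad\text{with}\qquad B\circ A=\hbar^{j-1}.
\label{eq34}
\end{equation}

\noindent{\it The map $A$.} Let $u\in(\cB^j_{U,f})_x$ be a cycle. Then $\d g\w\pi^*u=\hbar\,\d\pi^*u$, so $\pi^*u$ is a $\nabla$-closed section of $\cS^j$ near $Y_x$. If $u=D\eta$, then $\hbar\pi^*\eta$ is a section of $\cS^{j-1}$ and $\nabla(\hbar\pi^*\eta)=\pi^*u$. So $A[u]=[\pi^*u]$ is well defined.

\smallskip
\noindent{\it The trace.} Write $\cA_Y^{p,q}$ for the sheaf of smooth $(p,q)$-forms on $Y$, and $\cD_U^{p,q}$ for the sheaf of currents of bidegree $(p,q)$ on $U$. Form the total complexes
\begin{equation*}
\cA^\bu=\bigl(\cA_Y^{\bu,\bu}[[\hbar]],\ \bar\pd+\hbar\pd-\d g\w\bigr),\qquad
\cD^\bu=\bigl(\cD_U^{\bu,\bu}[[\hbar]],\ \bar\pd+\hbar\pd-\d f\w\bigr).
\end{equation*}
The inclusions $\cB^\bu_{Y,g}\ra\cA^\bu$ and $\cB^\bu_{U,f}\ra\cD^\bu$ are quasi-isomorphisms. To see this, take sections over a polydisc, use the finite filtration by $p$, and apply the Dolbeault lemma to each coefficient of $\hbar$. The sheaves $\cA^j$ are fine and $\pi$ is proper, so $\bH^j(Y_x,\cB^\bu_{Y,g})$ is the cohomology of $(\pi_*\cA^\bu)_x$.

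Direct image of currents preserves bidegrees, commutes with $\pd$ and $\bar\pd$, and satisfies $\pi_*(\d g\w\alpha)=\d f\w\pi_*\alpha$. So it is a chain map $\pi_*\cA^\bu\ra\cD^\bu$, and induces
\begin{equation*}
{\rm tr}:\bH^j(Y_x,\cB^\bu_{Y,g})\longra H^j .
\end{equation*}
Since $\pi$ is an isomorphism outside sets of measure zero, $\pi_*\pi^*u=u$ as currents. Hence ${\rm tr}[\pi^*u]=[u]$.

\smallskip
\noindent{\it The map $B$.} Define $\iota:\cS^\bu\ra\cB^\bu_{Y,g}$ by $\iota(\omega)=\hbar^{p-1}\omega$ for $\omega\in\cS^p$. This makes sense for $p=0$, because $\d g$ is generically nonzero and so $\cS^0=\hbar\,\O_Y[[\hbar]]$. It is a chain map, as $D(\hbar^{p-1}\omega)=\hbar^p\nabla\omega$. Set $B={\rm tr}\circ\iota_*$. Then
\begin{equation*}
BA[u]={\rm tr}\bigl[\hbar^{j-1}\pi^*u\bigr]=\hbar^{j-1}[u],
\end{equation*}
which is \eqref{eq34}.

\smallskip
By Proposition \ref{prop32} the target of $A$ is torsion-free. Therefore
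\begin{equation*}
T^j\subseteq\Ker A\subseteq\Ker\bigl(\hbar^{j-1}:H^j\ra H^j\bigr)\subseteq T^j .
\end{equation*}
This proves (a). It also shows that $A$ embeds $H^j/T^j$ in a free module of finite rank. So $H^j/T^j$ is free of finite rank, and Theorem \ref{thm2} gives the rank, proving (b). Part (c) follows from (a), (b) and Lemma \ref{lem21}. \qed

\begin{rem}
Equation \eqref{eq31} shows that $x\mapsto\dim E^j_n(f)_x$ is a constructible function. Our argument does not show that the sheaves $E^j_n(f)$ are constructible, since it does not control how the lattice $H^j/T^j$ moves inside $H^j[\hbar^{-1}]$ as $x$ varies. We do not know whether they always are.
\label{rem3}
\end{rem}

\section{Sharpness, and failure of constructibility}
\label{s4}

We now show that Theorem \ref{thm3} cannot be improved.

\begin{thm}
Let $m\ge1$ and $n=m+1$, and define $f:\C^n\ra\C$ by
\begin{equation*}
f(z,y_1,\ldots,y_m)=y_1^{2m}+\cdots+y_m^{2m}+z\,(y_1\cdots y_m)^2 .
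\end{equation*}
Then the spectral sequence $E_r(f)_0$ has a direct summand which, for $1\le r\le n-1$, consists of one copy of $\C\{z\}$ in each of the degrees $n-1$ and $n$. On this summand, $d_{n-1}$ is a monic ordinary differential operator of order $n-1$.

In particular $d_{n-1}\ne0$ and $\hbar^{n-2}T^n\ne0$. For $n\ge3$, the virtual de Rham complex \eqref{eq1} has cohomology sheaves with infinite-dimensional stalks, and is not constructible.
\label{thm4}
\end{thm}

If we add variables on which $f$ does not depend, pullback and restriction exhibit the old complex as a direct summand of the new one. So the exponent $j-1$ in Theorem \ref{thm3}(a) is sharp for all $2\le j\le n$.

\begin{ex}
For $f=y_1^4+y_2^4+zy_1^2y_2^2$ the failure can be seen by hand. The top cohomology of \eqref{eq1} at $0$ is the quotient of $\O_{\C^3,0}$ by the partial derivatives of $f$ and their multiples, and by the divergences of the vector fields $v$ with $v(f)=0$. The five quartics $y_i\,\pd f/\pd y_j$ and $\pd f/\pd z$ are linearly independent for small $z$. Comparing terms of degree $3$ and $4$ in $y$ in the equation $v(f)=0$, we find that the $\pd_z$-component of $v$ vanishes on the $z$-axis, and the $\pd_{y_i}$-components vanish there to second order. So ${\rm div}\,v$ vanishes on the $z$-axis, and the top cohomology surjects onto $\C\{z\}$.
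\end{ex}

\subsection{Proof of Theorem \ref{thm4}}
\label{s41}

Write $O=\C\{z\}$, $P=(y_1\cdots y_m)^2$ and $\d y=\d y_1\w\cdots\w\d y_m$. We may compute the spectral sequence from $C^\bu=(\Om^\bu_{\C^n,0})[[\hbar]]$, which agrees with the stalk of $\cB^\bu_{\C^n,f}$ modulo $\hbar$.

At $z=0$ the derivatives $\pd f/\pd y_i$ are $2m\,y_i^{2m-1}$. So together with $z$ they form a regular sequence, and the quotient by the $\pd f/\pd y_i$ is a free $O$-module with basis $y^c$, for $0\le c_i\le2m-2$. Consider the complex of relative forms in $y$, with differential $\hbar\d_y-\d_yf\w$. Solving order by order in $\hbar$, we find that it has cohomology only in degree $m$, and that this cohomology $N$ is a free $O[[\hbar]]$-module with basis $y^c\,\d y$. Separating forms with and without $\d z$, we obtain a morphism from $C^\bu$ to the complex
\begin{equation}
\hbar\pd_z-P:\ N\longra N
\label{eq41}
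\end{equation}
in degrees $m,m+1$, which is a quasi-isomorphism modulo $\hbar$.

The finite group $G=\{\zeta\in\C^m:\zeta_i^{2m}=1,\ (\zeta_1\cdots\zeta_m)^2=1\}$ acts by $y_i\mapsto\zeta_iy_i$, preserving $f$. The invariant monomials $y^c$ in our basis are $1,P,\ldots,P^{m-1}$. So the part of \eqref{eq41} which transforms like $\d y$ is a direct summand $N'\ra N'$, where $N'$ has basis $e_i=P^i\,\d y$ for $0\le i<m$.

A $G$-invariant element of $O[y]$ which is homogeneous of degree $2mi$ in $y$ can be written as $cP^i+\sum_lv_l\,\pd f/\pd y_l$. Here $c\in O$, with $c=0$ if $i\ge m$, and $v=\sum_lv_l\pd_{y_l}$ can be chosen homogeneous and $G$-invariant. In $N$ we have $v(f)\,\d y=\hbar\,({\rm div}\,v)\,\d y$, and ${\rm div}\,v$ is invariant of degree $2m(i-1)$. By induction there are $c_i\in O$ with
\begin{equation*}
P^m\,\d y=\textstyle\sum_{i=0}^{m-1}c_i\,\hbar^{m-i}e_i\quad\text{in $N'$.}
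\end{equation*}
Thus for $u\in O[[\hbar]]$, the differential of $N'\ra N'$ is
\begin{align*}
ue_i&\longmapsto\hbar(\pd_zu)e_i-ue_{i+1},\qquad 0\le i<m-1,\\
ue_{m-1}&\longmapsto\hbar(\pd_zu)e_{m-1}-\textstyle\sum_{i=0}^{m-1}c_iu\,\hbar^{m-i}e_i .
\end{align*}

The span of $e_0,\ldots,e_{m-2}$ and its image form a subcomplex which is acyclic modulo $\hbar$. In the quotient complex, the first term is $O[[\hbar]]e_{m-1}$. The second is identified with $O[[\hbar]]$ by $ue_i\mapsto\hbar^i\pd_z^iu$. So the quotient complex is
\begin{equation*}
\hbar^mL:\ O[[\hbar]]\longra O[[\hbar]],\qquad Lu=\pd_z^mu-\textstyle\sum_{i=0}^{m-1}\pd_z^i(c_iu).
\end{equation*}
Its pages $E_1,\ldots,E_m$ each consist of two copies of $O$, and $d_m=L$. This proves the first paragraph of the theorem. The statement on $T^n$ follows from Lemma \ref{lem21}(i). The cohomology of \eqref{eq1} is $E_2$, which contains $O$ when $m\ge2$. \qed

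\section{Homogeneous polynomials}
\label{s5}

\subsection{Pole orders and Betti numbers}
\label{s51}

In this section $f\in\C[x_1,\ldots,x_n]$ is a nonzero homogeneous polynomial of degree $\delta\ge2$, with $n\ge2$. It need not be reduced. Write $\d x=\d x_1\w\cdots\w\d x_n$. Our first application is the conjecture of Dimca \cite{Dimc}, in the form given in \cite{Lair}.

\begin{thm}
Let $q\ge1$, and let $a$ be a homogeneous polynomial of degree $q\delta-n$. Suppose $a/f^q$ is a sum of partial derivatives of elements of $\C[x_1,\ldots,x_n,1/f]$. Then there are polynomials $b_1,\ldots,b_n$ with
\begin{equation*}
\frac a{f^q}=\sum_{i=1}^n\frac\pd{\pd x_i}\Bigl(\frac{b_i}{f^{q+n-2}}\Bigr).
\end{equation*}
\label{thm5a}
\end{thm}

Let $C^\bu$ be the stalk of $\cB^\bu_{\C^n,f}$ at $0$. Give $x_i$ and $\d x_i$ weight $1$, and $\hbar$ weight $\delta$, so that $D$ raises weight by $\delta$. The part $C^\bu_k$ of weight $k$ is a finite-dimensional space of polynomial forms. Define $E^j_{r,k}$ as in Definition \ref{def21}, using only $\omega\in C^j_k$. Taking homogeneous components shows that it is a direct summand of $E_r^j(f)_0$.

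\begin{thm}
For all $j\ge 1$ we have
\begin{equation}
\dim\tilde H^{j-1}\bigl(f^{-1}(1)\bigr)=\sum_{k=0}^{j\delta}\dim E^j_{n,k}.
\label{eq51}
\end{equation}
\label{thm5b}
\end{thm}

The right hand side of \eqref{eq51} involves only elements of $C^\bu$ of weight at most $2n\delta$. They span a space of dimension at most $(2n+1)2^n\binom{2n\delta+n}n$, which is at most $(c\delta)^n$ for an absolute constant $c$. By Definition \ref{def21}, each $\dim E^j_{n,k}$ is computed from ranks of matrices of at most this size, whose entries are integers or, up to sign, coefficients of $f$.

\begin{cor}
Let $Z\subset\C^m$ be the common zero set of nonzero polynomials $g_1,\ldots,g_l$ of degree at most $s$. Then all the numbers $\dim H^i_{\rm c}(Z)$ are determined by the ranks of explicit matrices of size at most $(c(s+2))^{m+l+1}$, whose entries are integers or, up to sign, coefficients of the $g_i$.
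\end{cor}

\begin{proof}
Let $G_i(x_0,\ldots,x_m)$ be the homogenization of $g_i$ to degree $s$, and put $f=x_0\sum_{i=1}^ly_iG_i$. This has degree $s+2$ in $m+l+1$ variables. The map $(x,y)\mapsto(x_0,x_1/x_0,\ldots,x_m/x_0)$ makes $f^{-1}(1)$ an affine bundle over $\C^*\times(\C^m\setminus Z)$. So \eqref{eq51} gives the Betti numbers of $\C^m\setminus Z$, and Alexander duality gives the dimensions of $H^*_{\rm c}(Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm5a}}
\label{s52}

Write $\Om^j_k$ for the polynomial $j$-forms of weight $k$, and $\epsilon=\sum_ix_i\pd_{x_i}$ for the Euler vector field. For $j=n-1,n$, set $Q^j=\bigoplus_{p\ge1}\Om^j_{p\delta}\,\hbar^{-p}$. Then $\nabla=\hbar^{-1}D$ maps $Q^{n-1}$ to $Q^n$. Define a linear map $\Psi$ from $Q^j$ to rational $j$-forms by
\begin{equation*}
\Psi(\omega\hbar^{-p})=(p-1)!\,\omega/f^p .
\end{equation*}
It satisfies $\Psi\circ\nabla=\d\circ\Psi$.

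For $\omega\in\Om^n_{p\delta}$ we have
\begin{equation*}
\nabla\bigl(\iota_\epsilon\omega\,\hbar^{-p}\bigr)=\delta\bigl(p\,\omega\hbar^{-p}-f\omega\hbar^{-p-1}\bigr).
\end{equation*}
So modulo $\nabla Q^{n-1}\cap\Ker\Psi$, every element of $Q^n$ is equal to a single term $\omega\hbar^{-p}$. As $\Psi$ is injective on single terms, its kernel on $Q^n$ lies in $\nabla Q^{n-1}$.

By hypothesis $a\,\d x/f^q$ is exact. Taking homogeneous components, it lies in $\d\Psi(Q^{n-1})=\Psi(\nabla Q^{n-1})$. Hence $a\,\d x\,\hbar^{-q}\in\nabla Q^{n-1}$, so the class of $a\,\d x$ in $H^n(C^\bu)$ is torsion. Theorem \ref{thm3}(a) now gives $\eta\in C^{n-1}$ with
\begin{equation*}
\hbar^{n-1}a\,\d x=D\eta .
\end{equation*}
We may replace $\eta$ by its component of weight $(q+n-2)\delta$. Since $\Om^{n-1}_0=0$, this has the form $\sum_{p=1}^{q+n-2}\eta_p\,\hbar^{q+n-2-p}$ with $\eta_p\in\Om^{n-1}_{p\delta}$. Dividing by $\hbar^{q+n-1}$ and applying $\Psi$ gives
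\begin{equation*}
(q-1)!\,\frac{a\,\d x}{f^q}=\d\Bigl(\sum_{p=1}^{q+n-2}(p-1)!\,\frac{\eta_p}{f^p}\Bigr),
\end{equation*}
which proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm5b}}
\label{s53}

The Milnor fibre of $f$ at $0$ is homotopy equivalent to $f^{-1}(1)$. By \eqref{eq31} it is enough to show that $E^j_n(f)_0=\bigoplus_kE^j_{n,k}$, and that $E^j_{n,k}=0$ for $k>j\delta$.

For the first claim, let $\Theta$ be the operator on $C^\bu$ which multiplies the component of weight $k$ by $k$. For $\lambda\in\C$, let $G_\lambda$ multiply it by $(k-\lambda)^{-1}$ if $k\ne\lambda$, and by $0$ if $k=\lambda$. These operators preserve convergence and divisibility by powers of $\hbar$. They satisfy $D\Theta=(\Theta-\delta)D$ and $DG_\lambda=G_{\lambda+\delta}D$, and the same relations with $\hbar$ in place of $D$. So they act on $E^j_n(f)_0$.

Now $1-G_\lambda(\Theta-\lambda)$ is the projection to weight $\lambda$, taken to be zero if $\lambda\notin\Z_{\ge0}$. Hence the generalized $\lambda$-eigenspace of $\Theta$ is $E^j_{n,\lambda}$ for $\lambda\in\Z_{\ge0}$, and is zero otherwise. As $E^j_n(f)_0$ is finite-dimensional, the first claim follows.

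For the second claim we use the maps \eqref{eq34}. Let $t$ act on $\cB^p_{\C^n,f}$ by
\begin{equation*}
t=f+\hbar^2\pd_\hbar-(p-1)\hbar .
\end{equation*}
This commutes with $D$. The same formula on currents of bidegree $(p,q)$, and on forms on $Y$ with $g$ in place of $f$, commutes with the differentials of $\cD^\bu$ and $\cA^\bu$, and with $\pi_*$. Under $\iota$ it corresponds to the operator $t$ of Definition \ref{def3}. Thus $B$ is a morphism of $t$-modules.

By the first claim, \eqref{eq31} and Nakayama's lemma, $H^j/T^j$ has a basis of homogeneous cycles $u_i$. Their weights $k_i$ are the $k$ with $E^j_{n,k}\ne0$, counted with multiplicity. We have $D\iota_\epsilon+\iota_\epsilon D=\hbar L_\epsilon-\delta f$ and $(L_\epsilon+\delta\hbar\pd_\hbar)u_i=k_iu_i$. So in cohomology
\begin{equation*}
t[u_i]=\gamma_i\,\hbar\,[u_i],\qquad\gamma_i=k_i/\delta-j+1 .
\end{equation*}
That is, $H^j/T^j\cong\bigoplus_iM_{\gamma_i}$.

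Since $BA=\hbar^{j-1}$, the composition of $B$ with the projection to $M_{\gamma_i}$ is nonzero. Restrict it to the first step of the filtration in Proposition \ref{prop32} on which it does not vanish. This gives a nonzero morphism $M_\beta\ra M_{\gamma_i}$ for some $\beta\in(0,1]$. By \eqref{eq33} we have $\gamma_i\le\beta\le1$, so $k_i\le j\delta$. \qed

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{BaSa} D. Barlet and M. Saito, {\it Brieskorn modules and Gauss--Manin systems for non-isolated hypersurface singularities}, J. London Math. Soc. 76 (2007), 211--224.

\bibitem{BeFa} K. Behrend and B. Fantechi, {\it Gerstenhaber and Batalin--Vilkovisky structures on Lagrangian intersections}, pages 1--47 in {\it Algebra, arithmetic, and geometry}, Progr. Math. 269, Birkh\"auser, 2009.

\bibitem{BeOg} P. Berthelot and A. Ogus, {\it Notes on crystalline cohomology}, Princeton University Press, 1978.

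\bibitem{BiMi} E. Bierstone and P. Milman, {\it Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H oi, {\it Symmetries and stabilization for sheaves of vanishing cycles}, with an appendix by J. Sch\"urmann, J. Singul. 11 (2015), 85--151.

\bibitem{Dimc} A. Dimca, {\it On the de Rham cohomology of a hypersurface complement}, Amer. J. Math. 113 (1991), 763--771.

\bibitem{Grif} P. Griffiths, {\it On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969), 460--541.

\bibitem{GuSa} S. Gunningham and P. Safronov, {\it Deformation quantization and perverse sheaves}, Duke Math. J. 175 (2026).

\bibitem{Lair} P. Lairez, {\it Computing periods of rational integrals}, Math. Comp. 85 (2016), 1719--1752.

\bibitem{LiTe} J. Lipman and B. Teissier, {\it Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981), 97--116.

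\bibitem{SaSa} C. Sabbah and M. Saito, {\it Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems}, Algebr. Geom. 1 (2014), 107--130.

\bibitem{Sche} P. Scheiblechner, {\it Castelnuovo--Mumford regularity and computing the de Rham cohomology of smooth projective varieties}, Found. Comput. Math. 12 (2012), 541--571.

\bibitem{Stee} J. Steenbrink, {\it Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\end{thebibliography}
\end{document}
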